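\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.5em}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
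\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\ord}{ord}
\title{Divisible subgroups of Griffiths groups and Lawson homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A divisible group of cycle classes need not be algebraically trivial. We construct a smooth complex projective variety whose Griffiths group contains $\Q$. Consequently, Lawson homology contains $\Q$ in every homotopy degree on suitable smooth projective varieties, and the closure of rational equivalence can have Eilenberg--Mac Lane factors $K(\Q,m)$ for all $m\geq1$. The cycles come from Hecke translates of a fiber of a Kuga variety over a very general curve in a compact Shimura variety of type $\mathrm U(3,3)$. The proof uses a construction that annihilates any homologically trivial correspondence inside a smooth projective variety, together with a global obstruction to algebraic equivalence.
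\end{abstract}
\maketitle

\section{Introduction}
Over the complex numbers, algebraically trivial cycle classes come from points of Jacobians and therefore form a divisible group. For divisors and zero-cycles the quotient by this group is finitely generated. In those cases algebraic equivalence can be read off from the abstract Chow group, as its largest divisible subgroup. Is the same true in intermediate dimensions? Equivalently, must every divisible subgroup of a Griffiths group be zero? Such a subgroup would escape every invariant of Chow groups with values in a finite group.

The known examples point in the opposite direction. Griffiths groups can have infinite rank \cite{Clemens}, need not be divisible \cite{BE}, can be infinite modulo a prime \cite{Schoen02,RS,Totaro}, and can have infinite torsion of fixed exponent \cite{Schreieder}. In codimension two the corank of the divisible torsion is bounded by the third Betti number \cite[Proposition 4.1]{CTV}. Divisibility theorems for other motivic groups are proved in \cite{CTS}. We know of no earlier example of a nonzero divisible subgroup of a Griffiths group.

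The same question arises for the topology of cycle spaces. With finite coefficients, Lawson homology is a motivic theory \cite{SV}, and Suslin's conjecture then reduces to a finite generation statement in high degrees \cite{Beilinson}. Hu \cite{Hu} showed that the higher Lawson homology is carried by the closure of rational equivalence, that the remaining quotient has a free fundamental group, and that the closure can have homotopy groups of infinite rank. This leaves open whether its homotopy groups can contain anything that finite coefficients do not see. We prove that they can, and that the Griffiths group already does.

\medskip
\noindent\textit{Conventions.}
Varieties are reduced and complex, and may be disconnected. Sheaves are taken in the analytic topology, and cohomology has complex coefficients unless others are displayed. We write $F^\bullet$ for Hodge filtrations. Let $A_p(X)\subset\CH_p(X)$ be the algebraically trivial classes, and put
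\[
 \NS_p(X)=\CH_p(X)/A_p(X),\qquad
 \Griff_p(X)=\ker\bigl(\NS_p(X)\to H_{2p}(X,\Z)\bigr).
\]
An omitted index means the sum over all dimensions. As in \cite{Hu}, $Z_p(X)$ is the group of $p$-cycles with the Chow topology, $L_pH_{2p+m}(X)=\pi_mZ_p(X)$, and $\CR_p(X)$ is the closure of the subgroup of rationally trivial cycles.

\begin{theorem}\label{thm:main}
There are a smooth connected complex projective variety $X$ and an integer $p\geq1$ such that $\Griff_p(X)$ contains a subgroup isomorphic to $\Q$.
\end{theorem}

\begin{corollary}\label{cor:chow}
For this $X$, the largest divisible subgroup of $\CH_p(X)$ is strictly larger than $A_p(X)$. Moreover, $\NS_p(U)$ contains $\Q/\Z$ for some Zariski open $U\subset X$.
\end{corollary}

\begin{theorem}\label{thm:lawson}
Let $X,p$ be as in Theorem~\ref{thm:main}, let $E$ be a very general elliptic curve, and put $X_a=X\times E^a$.
\begin{enumerate}
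\item For $0\leq m\leq a$, the group $L_pH_{2p+m}(X_a)$ contains $\Q$.
\item For $1\leq m\leq a$, the group $\pi_m\CR_p(X_a)$ contains $\Q$, and $K(\Q,m)$ is a factor of the weak homotopy type of $\CR_p(X_a)$.
\end{enumerate}
\end{theorem}

These degrees lie below the range of Suslin's conjecture. The dimensions of $X$ and of the cycles are large, and we do not try to reduce them.

The source of divisibility is simple. A Hecke operator of degree $n$ turns a fiber of a Kuga variety into a sum of $n$ isogenous fibers. When the fiber moves over a curve with large monodromy, these $n$ cycles become algebraically equivalent. If the operator is invertible modulo $n$, the original class is therefore divisible by $n$. The mechanism recalls the norm relations of Euler systems and Nori's use of isogenies in \cite{Nori89}.

Two difficulties remain. First, the invertibility is known only in cohomology. We express all the required relations through one homologically trivial correspondence, and annihilate it in an auxiliary smooth projective variety. Second, the resulting class must be shown not to be algebraically trivial. For this we use the analytic continuation of solutions of an overdetermined system, the Ax--Lindemann theorem, and superrigidity.

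Section~\ref{sec:annihilate} constructs the auxiliary variety. Section~\ref{sec:theta} collects the automorphic input. Section~\ref{sec:hecke} proves divisibility, and Section~\ref{sec:obstruction} proves nontriviality. The results above are deduced in Section~\ref{sec:conclusion}.

\section{Annihilating a homologically trivial correspondence}\label{sec:annihilate}
Let $\cV\to S$ be a smooth projective morphism with connected fibers, over a smooth connected quasi-projective base. The following condition is the cohomological shadow of algebraic triviality on the geometric generic fiber.

\begin{definition}\label{def:negligible}
A class $\beta\in F^jH^i(\cV)$ is \emph{negligible} if there are a nonempty \'etale $\cU\to S$, a smooth family $\mathcal C\to\cU$ of connected affine curves with disjoint sections $c_0,c_1$, and a class $\gamma\in F^jH^i(\cV\times_S\mathcal C)$ such that
\[
 \beta|_{\cV\times_S\cU}=c_1^*\gamma-c_0^*\gamma.
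\]
\end{definition}

\begin{theorem}\label{thm:annihilate}
Let $P,P_1$ be smooth, projective and equidimensional, and let $\Phi\in\CH(P_1\times P)$ be a class of pure dimension that vanishes in rational cohomology. Let $\zeta\in\CH^{\dim P+1}(P\times\cV)$ and $\omega\in H^{N,0}(P)$. Suppose that $\zeta^*\omega\in F^{N+1}H^{N+2}(\cV)$ is not negligible.

Then for a very general fiber $V=\cV_s$ there are a smooth connected projective variety $X$ and a homomorphism
\[
 g:\NS(P\times V)\longrightarrow\NS(X),
\]
raising dimensions by a constant, such that $g$ vanishes on $\Phi_*\NS(P_1\times V)$ and $g(\zeta_s)$ has infinite order.
\end{theorem}

\subsection{Supports invisible to cohomology}
Fix $r>\dim(P_1\times P)+1$. Let $Q$ be a smooth quadric of dimension $2r$, with hyperplane class $h$. Let $\alpha\in\CH^r(Q)$ be the difference of two $r$-planes of opposite rulings. Then $h\alpha=0$ and $\deg\alpha^2=\pm2$.

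\begin{lemma}\label{lem:support}
There are a smooth projective variety $\widetilde R$, a morphism $\widetilde R\to P\times Q$ with image $R$, and an integer $n_1>0$ such that $\omega\otimes\alpha$ pulls back to zero in $H^*(\widetilde R)$, and $n_1\Phi\times\alpha$ is represented by a cycle on $P_1\times R$.
\end{lemma}
\begin{proof}
Put $Y=P_1\times P\times Q$ and $\Psi=\Phi\times\alpha$, of codimension $c\geq r$. Let $H=H'+h$, with $H'$ ample on $P_1\times P$. Choose $\kappa\in K_0(Y)$ with $\operatorname{ch}\kappa=n\Psi$ in $\CH(Y)_\Q$, for some $n>0$. Write $\kappa=[E_0]-a[\mathcal O(-tH)]$ with $E_0$ a vector bundle and $a\geq c$. For $u$ large, $E=E_0((t+u)H)$ is ample and globally generated of rank $a$, and
\[
 \operatorname{ch}E=ae^{uH}+n\Psi e^{(t+u)H}.
\]
Thus $E$ has the same Chern classes as $\mathcal O(uH)^{\oplus a}$ in rational cohomology, while in $\CH(Y)_\Q$
\begin{equation}\label{eq:chern}
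 c_c(E)=\tbinom ac(uH)^c+(-1)^{c-1}(c-1)!\,n\Psi.
\end{equation}

Let $R_1\subset Y\times\PP^{a-c}$ be the zero locus of a general section of $E\boxtimes\mathcal O(1)$. It is smooth of dimension $\dim\Phi+r<2r$, and its class pushes forward to $c_c(E)$ on $Y$. By Sommese's Lefschetz theorem \cite[Theorem 7.1.1]{Laz}, restriction of cohomology to $R_1$ is bijective in degrees below $\dim R_1$. Dually, the Gysin map is injective in degrees above $\dim R_1$. With $\eta=c_1(\mathcal O(1))$, the Gysin image of $(\omega\otimes\alpha)|_{R_1}$ is
\[
 (\omega\otimes\alpha)(uH+\eta)^a=(\omega\otimes\alpha)(uH'+\eta)^a=0,
\]
because $a>\dim(P_1\times P\times\PP^{a-c})$. Hence $(\omega\otimes\alpha)|_{R_1}=0$.

The class $\alpha$ also restricts to zero on a smooth hyperplane section $Q'\subset Q$. Since $c>\dim(P_1\times P)$, the class $H^c$ is a multiple of $h$ and is supported over $Q'$. By \eqref{eq:chern}, we may take $\widetilde R=R_1\sqcup(P\times Q')$.
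\end{proof}

\subsection{A singular variety carrying the relation}
The next step uses joins in the manner of Lawson's suspension theorem \cite{Lawson}. Embed $P\times Q$ in a projective space by the Segre product of an embedding of $P$ and $Q\subset\PP^{2r+1}$. Put $j=\dim(P\times Q\times V)$. In a larger projective space $\PP$, choose a $\PP^j$ disjoint from the first space. Let $J$ be the join of $R$ and $\PP^j$, and set
\[
 Z=(P\times Q)\cup J,\qquad\text{so that}\qquad Z\setminus J=(P\times Q)\setminus R.
\]

\begin{lemma}\label{lem:join}
For every $y\in\CH(P_1\times V)$, the class $n_1\Phi_*(y)\times\alpha$ vanishes in $\CH(Z\times V)$.
\end{lemma}
\begin{proof}
The variety $J\setminus\PP^j$ is a vector bundle of rank $j+1$ over $R$. By localization, $\CH_i(\PP^j\times V)$ therefore surjects onto $\CH_i(J\times V)$ for $i\leq j$. Since it injects into $\CH_i(\PP\times V)$, so does $\CH_i(J\times V)$.

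By Lemma~\ref{lem:support}, our class is represented by a cycle on $R\times V\subset J\times V$. Its image in $\CH(\PP\times V)$ is zero, because $\alpha$ vanishes in $\CH(\PP^{2r+1})$.
\end{proof}

\subsection{Smoothing and specialization}
We use Nori's connectivity theorem \cite[Theorem 4]{Nori93} in the following form. Let $S_1$ parametrize tuples of hypersurface sections, of sufficiently large degrees, of a smooth projective variety $Y$, with complete intersections of dimension $n$. For every smooth morphism $\mathcal B\to S_1$, restriction from $Y\times\mathcal B$ to the family of complete intersections over $\mathcal B$ is bijective on $H^i(-,\Q)$ for $i<2n$. Degenerations of varieties containing prescribed cycles are used to detect Griffiths classes in \cite{RC} as well.

\begin{proof}[Proof of Theorem~\ref{thm:annihilate}]
Let forms $f_1,\ldots,f_b$ of one degree $\delta$ cut out $Z\subset\PP$ as a set. Choose integers
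\[
 2w>N+2,\qquad r_1\geq w+b+\dim\PP.
\]
Let $Q_1$ be a smooth quadric of dimension $2r_1$, with classes $h_1,\alpha_1$ as above, and let $\Pi\subset Q_1$ be an $r_1$-plane. Let $S_1$ parametrize a complete intersection $Y_1\subset Q_1$ of dimension $r_1+w$ and a further hypersurface section $D=\{\sigma=0\}\subset Y_1$. Take the degrees large enough for Nori's theorem to apply to both. Choose $(s,s_1)\in S\times S_1$ generic over a countable algebraically closed field of definition of the algebraic data. Then $W=\Pi\cap Y_1$ is smooth of dimension $w$ and codimension $r_1$.

Consider the subscheme $\mathcal X\subset Y_1\times\PP\times\mathbb A^1$ given by
\[
 \sigma(y)f_i(x)=t\,G_i(y,x)\qquad(1\leq i\leq b).
\]
Here the $G_i$ are general forms of bidegree $(\deg\sigma,\delta)$ vanishing on $W\times\PP$. Every fiber contains $W\times Z$. The fiber $\mathcal X_1$ is smooth of codimension $b$ away from $W\times\PP$, by Bertini. At a point of $W\times\PP$, the derivatives of the $G_i$ normal to $W$ form an arbitrary $b\times r_1$ matrix. Such matrices drop rank in codimension $r_1-b+1>\dim(W\times\PP)$, so $\mathcal X_1$ is smooth there too.

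Take $t$ transcendental over a countable field of definition of everything chosen so far. Then $X=\mathcal X_t\times V$ is smooth, connected and projective. Define
\[
 g(x)=n_1\,[W]\times x\times\alpha
\]
through the inclusions $W\times P\times Q\times V\subset W\times Z\times V\subset X$. Lemma~\ref{lem:join} gives $g\Phi_*=0$.

Suppose that $g(\zeta_s)$ is torsion. The variety $X$ is a base change of the geometric generic fiber of $\mathcal X\times V\to\mathbb A^1$. Algebraic equivalence specializes in a projective family, by properness of relative Chow varieties and Zariski's connectedness theorem. Hence a nonzero multiple of $[W]\times\zeta_s\times\alpha$ is algebraically trivial on $\mathcal X_0\times V$. As a set, $\mathcal X_0=(Y_1\times Z)\cup(D\times\PP)$, and it contains $(Y_1\setminus D)\times((P\times Q)\setminus R)$ as an open subset. Restriction and localization \cite[Section 10.3]{Fulton} give, in $\CH(Y_1\times P\times Q\times V)_\Q$,
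\begin{equation}\label{eq:relation}
 [W]\times\zeta_s\times\alpha=\Gamma_{c_1}-\Gamma_{c_0}+\xi_D+\xi_R.
\end{equation}
Here $\Gamma$ is a family of cycles over a smooth connected affine curve, with $c_0\neq c_1$. The class $\xi_D$ is pushed forward from $D\times P\times Q\times V$, and $\xi_R$ from $Y_1\times\widetilde R\times V$.

Spread \eqref{eq:relation} over a smooth morphism $\cU\to S\times S_1$, with curve family $\mathcal C\to\cU$. Take cohomology classes, multiply by $\omega\otimes\alpha$, and integrate over $P\times Q$. The term $\xi_R$ disappears by Lemma~\ref{lem:support}. On the family with fibers $Y_1\times V$ we obtain
\[
 \pm2\,[W]\cup\zeta^*\omega=c_1^*\gamma'-c_0^*\gamma'+i_*\delta'.
\]
The class $\gamma'$ lies in $F^{r_1+N+1}H^{2r_1+N+2}$ of the family with the curve adjoined. The class $\delta'$ has degree $2r_1+N$ on the family with fibers $D\times V$, whose inclusion is $i$.

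Both degrees lie in the range of Nori's theorem, because $N+2<2w$. Apply it with the bases $\cV\times_S\cU$ and $\cV\times_S\mathcal C$. The classes and the relation lift uniquely from $Y_1$ and $D$ to $Q_1$, compatibly with the Hodge filtration:
\[
 \pm2\,[\Pi]\otimes\zeta^*\omega=c_1^*\widetilde\gamma-c_0^*\widetilde\gamma+(\deg\sigma)\,h_1\cup\widetilde\delta.
\]
Multiply by $\alpha_1$ and integrate over $Q_1$. Since $h_1\alpha_1=0$ and $\deg(\alpha_1\cdot\Pi)=\pm1$, this writes $\zeta^*\omega$ as $c_1^*\gamma-c_0^*\gamma$ with $\gamma\in F^{N+1}H^{N+2}(\cV\times_S\mathcal C)$. Restricting to a locally closed subvariety of $\cU$ that is \'etale over $S$ shows that $\zeta^*\omega$ is negligible, a contradiction.
\end{proof}

\section{A theta series on a unitary Shimura variety}\label{sec:theta}
Put $\mathsf F^+=\Q(\sqrt2)$ and $\mathsf F=\mathsf F^+(\sqrt{-15})$. Let $\mathsf V$ be a six-dimensional Hermitian space over $\mathsf F$, of signature $(3,3)$ at one real place $\infty_1$ and definite at the other place $\infty_2$. The group $G=\mathrm U(\mathsf V)$ is anisotropic. Its symmetric domain is
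\[
 \mathbb D=\{z\in M_3(\C):z^*z<1\}.
\]
Fix an $\mathcal O_{\mathsf F}$-lattice $\mathsf L\subset\mathsf V$ and a neat compact open subgroup $K\subset G(\mathbb A_f)$ preserving it. The smooth projective ninefold
\[
 M=G(\mathsf F^+)\backslash\bigl(\mathbb D\times G(\mathbb A_f)/K\bigr)
\]
carries a projective abelian scheme $\mathcal A$ with $\mathcal O_{\mathsf F}$-action, whose fiber over $[z,x]$ is $(\mathsf V\otimes\mathbb R)/x\mathsf L$. Let
\[
 P=\mathcal A\times_M\mathcal A\times_M\mathcal A.
\]
The first cohomology of the fibers of $\mathcal A$ splits into local systems $\mathbb U_\tau$ indexed by the embeddings of $\mathsf F$. Fix $\tau$ above $\infty_1$. Then $\mathbb U_\tau$ is the tautological complex variation of weight one, with Hodge numbers $(3,3)$. Put $\VV=\Sym^3\mathbb U_\tau$. The space $H^i(M,\VV)$ is a direct summand of $H^{i+3}(P)$.

Fix a finite set $\Sigma$ of places outside which all data are unramified. An element $x\in G(\mathbb A_f)$ trivial at $\Sigma$ gives two finite \'etale maps $M_x\to M$ and a quasi-isogeny between the two pullbacks of $\mathcal A$. Multiplying it by a positive integer that makes it an isogeny, we obtain a Hecke correspondence
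\begin{equation}\label{eq:heckecorr}
 P\xleftarrow{\ p_1\ }P\times_MM_x\xrightarrow{\ p_2\ }P,
\end{equation}
with $p_1$ \'etale. Let $\mathcal H\subset\CH^{\dim P}(P\times P)$ be the ring generated by these correspondences and by the isogenies of $P$ given by nonsingular matrices in $M_3(\mathcal O_{\mathsf F})$.

For a degree one prime $v$ of $\mathsf F$ outside $\Sigma$, of norm $q$, the local group is $\mathrm{GL}_6(\Q_q)$. Let $T_v\in\mathcal H$ correspond to $\operatorname{diag}(q,1,\ldots,1)$, with multiplier $q$. Its covering $p_1$ parametrizes the lines, or dually the hyperplanes, of the $\mathbb F_q$-vector space $\mathcal A[v]$. It has degree
\[
 d_v=1+q+\cdots+q^5.
\]

\begin{proposition}\label{prop:theta}
For suitable $K$ and $\Sigma$ there are a nonzero form $\omega\in H^{6,0}(P)\cap H^3(M,\VV)$, an element $e\in\mathcal H$, an integer $e_0>0$, and a number field $\mathsf E\supset\mathsf F$ with the following properties.
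\begin{enumerate}
\item One has $T_v^*\omega=\lambda_v\omega$, where
\[
 \lambda_v=u_v\bigl(1+q+q^2+q^3+q^4+q^2\psi(v)\bigr).
\]
Here $u_v\in\mathsf E$ is a unit outside $q$, and $\psi$ is an $\mathsf E$-valued algebraic Hecke character of $\mathsf F$ of weight zero and nonzero infinity type.
\item The operator $e^*/e_0$ is a projector of $H^*(P,\Q)$ that fixes $\omega$ and commutes with every $T_v^*$. Its image lies in even degrees, and the eigenvalues of $T_v^*$ on this image are conjugates of $\lambda_v$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use theta lifts to $G$ from the unitary group of a skew-Hermitian line. They are the summands of the Weil representations of $G(\mathbb A)$ under the center. They depend on a unitary Hecke character $\mu$ of $\mathsf F$ extending the quadratic character of $\mathsf F/\mathsf F^+$, and they are permuted by twisting with automorphic characters of the determinant. We need three known facts.

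\smallskip
\noindent(a) At $\infty_1$ these lifts are the ladder representations of $\mathrm U(3,3)$. Those having $(\mathfrak g,K_\infty)$-cohomology with some finite dimensional coefficient are the modules $A_{\mathfrak q}(\lambda)$ with Levi subgroup $\mathrm U(1)\times\mathrm U(2,3)$ or $\mathrm U(1)\times\mathrm U(3,2)$. Their cohomology lies in the degrees $3,5,\ldots,15$. There is a nonzero global lift $\pi$, trivial at $\infty_2$, which contributes a class of type $(6,0)$ to $H^3(M,\VV)$ for small $K$. Its lowest $K_\infty$-type at $\infty_1$ is a sixth symmetric power, up to a character. See \cite[Chapter VIII]{BW} and \cite{Li}. We take $\omega$ to be such a class.

\smallskip
\noindent(b) Let $\chi(y)$ be the value of the central character of $\pi$ at $y/\bar y$, and put $\psi=\chi\mu^{-6}$. The unramified theta correspondence gives
\begin{equation}\label{eq:L}
 L^\Sigma(s,\pi\times\mu^{-1})=L^\Sigma(s,\psi)\prod_{i=-2}^{2}\zeta_{\mathsf F}^\Sigma(s+i).
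\end{equation}
At a split prime the Satake parameter is $\mu(v)\{q^{-2},q^{-1},1,q,q^2,\psi(v)\}$; see \cite[Appendix D]{Liu}.

\smallskip
\noindent(c) Let $\pi'$ be a cuspidal representation of an $n$-dimensional unitary group, $\eta$ a unitary Hecke character, and $a>1$ an integer. If $L^\Sigma(s,\pi'\times\eta)$ is holomorphic for $\operatorname{Re}s>(a+1)/2$ and has a pole at $(a+1)/2$, then $\pi'$ is, up to a twist, a theta lift from a skew-Hermitian space of dimension $n-a$. This is \cite[Theorem 10.1]{BMM}; see also \cite[Theorem B.4]{Liu}. This criterion does not use the endoscopic classification.

\smallskip
The eigenvalue of $T_v$ is $q^3\cdot q^{5/2}$ times the trace of the Satake parameter. This gives (i), with $u_v=q^{7/2}\mu(v)$, which is a value of an algebraic Hecke character. Opposite conventions only replace $\mu,\psi$ by their inverses. At $\infty_2$ we have $\psi=\mu^{-6}$. This is nontrivial, since $\mu$ has infinity type an odd power of $y/|y|$.

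For (ii), apply Matsushima's formula. The subspace of $H^*(M,\VV)$ on which the Hecke operators outside $\Sigma$ act as on $\omega$ comes from automorphic representations $\pi'$ agreeing with $\pi$ outside $\Sigma$. They are cuspidal and have the $L$-function \eqref{eq:L}, whose rightmost pole is at $s=3$. By (c) with $a=5$, they are theta lifts from a line. By (a), the subspace lies in odd degrees of $H^*(M,\VV)$, hence in even degrees of $H^*(P)$.

The projector onto it comes from $\mathcal H\otimes\overline\Q$. Indeed, diagonal matrices isolate $H^*(M,\mathbb U_\tau^{\otimes3})$, permutation matrices then isolate $H^*(M,\VV)$, and Hecke operators isolate the eigenspace. The distinct Galois conjugates of this projector are mutually orthogonal, and their images lie in the same degrees. Their sum comes from $\mathcal H\otimes\Q$. Clearing denominators gives $e$.
\end{proof}

Separating even from odd cohomology by Hecke operators is the idea of Morel and Suh \cite{MS}. We need it for only one system of eigenvalues.

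\section{Hecke translates and divisibility}\label{sec:hecke}
Choose a connected component $B=\Gamma\backslash\mathbb D$ of $M$ over which $\omega\neq0$. The group $\Gamma$ is a torsion free congruence subgroup of $\mathrm{SU}(\mathsf V)$. Fix a very ample class $H$ on $B$. Let $S\subset|H|^8$ parametrize the smooth complete intersection curves, let $\cT\subset B\times S$ be the universal curve, and put $\cV=P\times_M\cT$. Let $\Delta\subset P\times\cV$ be the graph of the projection $\cV\to P$, and set
\begin{equation}\label{eq:zeta}
 \zeta=e_*(\Delta\cdot H),\qquad\text{so that}\qquad\zeta^*\omega=e_0\,\omega\cup H.
\end{equation}
Fix $s\in S$, with fibers $T=\cT_s$ and $V=\cV_s$. The ring $\mathcal H$ acts on $\NS(P\times V)$ through the first factor.

\subsection{The group of translates}
Consider a connected finite \'etale cover $T'\to T$, a morphism $\bar f:T'\to M$, and an $\mathcal O_{\mathsf F}$-linear isogeny $f:V\times_TT'\to\bar f^*P$. For $t'\in T'$ above $t\in T$, the graph of $f$ over $t'$ is a subvariety of $P\times V_t\subset P\times V$. Its class $z_f\in\NS(P\times V)$ does not depend on $t'$, because $T'$ is connected. Let $\cD$ be the subgroup generated by all the classes $z_f$. Taking $T'=T$ and $f$ the identity shows that $\zeta_s\in e\cD$.

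\begin{lemma}\label{lem:translates}
The group $\cD$ is stable under $\mathcal H$. For every $\xi\in\cD$, one has $T_v\xi\in d_v\cD$ for all but finitely many $v$.
\end{lemma}
\begin{proof}
An isogeny of $P$ sends $z_f$ to the class of the composite isogeny. The correspondence \eqref{eq:heckecorr} sends the graph over $t'$ to the sum of the graphs over the points of $T'\times_MM_x$ above $t'$. This proves stability. It also shows that $T_vz_f=d_vz_{f'}$ for a single $f'$ whenever the cover of $T'$ attached to $T_v$ is connected.

By the Lefschetz theorem, $\pi_1T'$ maps onto a subgroup of finite index in $\Gamma$. By strong approximation, it acts on $\mathcal A[v]$ through $\mathrm{SL}_6(\mathbb F_q)$, surjectively, for almost all $v$. If $q$ is prime to the degree of $f$, then $\bar f^*\mathcal A[v]^{\oplus3}\cong\mathcal A[v]^{\oplus3}$ over $T'$, and so $\bar f^*\mathcal A[v]\cong\mathcal A[v]$. The action on lines and on hyperplanes is therefore transitive, and the cover is connected.
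\end{proof}

\begin{lemma}\label{lem:primes}
There is an integer $C_0>0$ with the following property. For every prime $\ell$ and every $a\geq1$, there are infinitely many $v$ such that $\ell^a$ divides $d_v$ and $\lambda_v$ divides $C_0$ in $\mathcal O_{\mathsf E}\otimes\Z_{(\ell)}$.
\end{lemma}
\begin{proof}
Let $\mathfrak f$ be a modulus for $\psi$. Choose two totally split primes $\mathfrak p$ of $\mathsf F$, with different residue characteristics prime to $\mathfrak f$, and put $\mathfrak a=\mathfrak p/\bar{\mathfrak p}$. Each $\mathfrak a$ has norm one. Since $\psi$ has weight zero and nonzero infinity type, $\psi(\mathfrak a)$ is not a unit, hence not a root of unity. Let $C_0$ be divisible by the numerators of $\psi(\mathfrak a)^i-1$, for both choices of $\mathfrak a$ and all $1\leq i\leq[\mathsf E:\Q]$.

Given $\ell$, use an $\mathfrak a$ prime to $\ell$. We may assume $a>\ord_\ell C_0$. Every imaginary subfield of $\mathsf F$ is ramified at both $3$ and $5$, so $\mathsf F\cap\Q(\mu_{\ell^a})$ is real. By Chebotarev's theorem there is an ideal $\mathfrak b$, prime to $\ell\mathfrak f$, of norm $-1$ modulo $\ell^a$.

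For a prime $\mathfrak l\mid\ell$ of $\mathsf E$, at most one $i\in\{0,\ldots,[\mathsf E:\Q]\}$ satisfies
\[
 \ord_{\mathfrak l}\bigl(1+\psi(\mathfrak a^i\mathfrak b)\bigr)>\ord_{\mathfrak l}C_0,
\]
as one sees by subtracting two such expressions. Hence some $i$ satisfies this inequality for no $\mathfrak l$. There are infinitely many degree one primes $v$ in the ray class of $\mathfrak a^i\mathfrak b$ modulo $\ell^a\mathfrak f$. For these, modulo $\ell^a$,
\[
 q\equiv-1,\qquad d_v\equiv0,\qquad\lambda_v\equiv u_v\bigl(1+\psi(\mathfrak a^i\mathfrak b)\bigr).\qedhere
\]
\end{proof}

\subsection{One correspondence for all Hecke relations}
Let $d$ be the rank of $e$ on $H_*(P,\Q)$. Define
\[
 \Phi=\sum_{\sigma\in\mathfrak S_{d+1}}\operatorname{sgn}(\sigma)\,e^{\otimes(d+1)}\circ\sigma\ \in\CH(P^{d+1}\times P^{d+1}).
\]
The image of $e$ lies in even degrees and has dimension $d$, so $\Phi$ vanishes in rational cohomology. Regard $\Phi$ as a correspondence from $P_1=P^{2d+1}$ to the first output factor $P$. The next identity is the trace form of the Cayley--Hamilton theorem, as used by Kimura \cite{Kimura}. What matters here is that $\Phi$ does not depend on the operator.

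\begin{lemma}\label{lem:cayley}
For $\Theta\in\mathcal H$, let $c_i\in\Z$ be the trace of $e\Theta$ on the $i$th exterior power of the image of $e$ in homology. For every $\xi\in\NS(P\times V)$,
\[
 d!\sum_{i=0}^d(-1)^ic_{d-i}\,(e\Theta)^ie\,\xi\ \in\ \Phi_*\NS(P_1\times V).
\]
\end{lemma}
\begin{proof}
Apply $\Phi_*$ to $\xi\times\Theta^{\times d}$. Here $\xi$ occupies the first input factor, and each copy of $\Theta$ joins one of the other outputs to the corresponding input. Suppose that the cycle of $\sigma$ through the first index has length $i+1$. That cycle contributes $(-1)^i(e\Theta)^ie\,\xi$, and it can be chosen in $d!/(d-i)!$ ways. Any other cycle, of length $k$, contributes $(-1)^{k-1}$ times the Lefschetz number of $(e\Theta)^k$. By evenness, this number is the trace on the image of $e$. The sum over the permutations of the remaining indices is therefore $(d-i)!\,c_{d-i}$. The $c_i$ are integers because $e\Theta$ preserves the integral lattice.
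\end{proof}

\begin{proposition}\label{prop:divisible}
Put $C=d!\,(e_0C_0)^d$. If a homomorphism $g$ on $\NS(P\times V)$ vanishes on $\Phi_*\NS(P_1\times V)$, then $C\,g(e\cD)$ is divisible.
\end{proposition}
\begin{proof}
Write $\mathcal E=g(e\cD)$, and fix $\ell$, $a$ and $\xi\in\cD$. Choose $v$ as in Lemma~\ref{lem:primes} with $T_v(e\xi)\in d_v\cD$, which is possible by Lemma~\ref{lem:translates}. In Lemma~\ref{lem:cayley} with $\Theta=T_v$, all terms with $i>0$ then lie in $\ell^ae\cD$. Hence
\[
 d!\,c_d\,g(e\xi)\in\ell^a\mathcal E.
\]
By Proposition~\ref{prop:theta}(ii), $c_d$ is $e_0^d$ times a product of $d$ conjugates of $\lambda_v$. It therefore divides $(e_0C_0)^d$ in $\Z_{(\ell)}$.

Integers prime to $\ell$ are invertible on $\mathcal E/\ell^a\mathcal E$, so $C\mathcal E\subset\ell^a\mathcal E$. With $k=\ord_\ell C$ and $a=k+1$, this gives $\ell^k\mathcal E\subset\ell^{k+1}\mathcal E$. Multiplying by $C/\ell^k$ yields $C\mathcal E=\ell C\mathcal E$, for every $\ell$.
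\end{proof}

\section{The obstruction to algebraic equivalence}\label{sec:obstruction}
\begin{theorem}\label{thm:obstruction}
The class $\omega\cup H\in F^7H^8(\cV)$ is not negligible.
\end{theorem}

We first show that the relevant classes have coefficients in a complex of sheaves pulled back from $B$. We then show that these coefficients can be reduced to a local system, where the degree of $H$ on a curve gives the obstruction.

\subsection{The filtered de Rham complex}
For a holomorphic submersion $\rho:\cY\to B$, let $\DR_\cY$ be the holomorphic de Rham complex of $\rho^{-1}\VV$. Its subcomplex $F^6\DR_\cY$ has terms $F^{6-i}\VV\otimes\Omega_\cY^i$ and begins in degree three. Put
\[
 \cK=F^6\DR_B[3],\qquad\cP=\mathcal H^0(\cK),\qquad\cP'=\mathcal H^1(\cK).
\]
Thus $\omega\in H^0(B,\cP)$.

On $\mathbb D$, the bundle $F^1\mathbb U_\tau$ is the graph of $z\in\operatorname{Hom}(U_1,U_0)$, for two three-dimensional spaces $U_1,U_0$. In the frame obtained by applying $\exp(z)$ to a flat frame, the Hodge filtration is constant and
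\[
 \Gr^a\VV=\Sym^aU_1\otimes\Sym^{3-a}U_0,\qquad\Omega^1=U_1\otimes U_0^*,\qquad\nabla=d+\theta,
\]
where the Higgs field $\theta$ has constant coefficients.

The complex $(\Gr\VV\otimes\Omega^\bullet,\theta)$ computes the cohomology of the abelian Lie algebra $\operatorname{Hom}(U_1,U_0)$. By Kostant's theorem \cite{Kostant}, this cohomology has one irreducible component for each shuffle of bases of $U_0$ and $U_1$. The component lies in the degree given by the length of the shuffle, and its extremal vector involves the cube of the first letter. It follows that the cohomology lies only in $\Gr^0\VV$ and $\Gr^3\VV$, and that the part in $\Gr^3\VV$ vanishes in degrees below three. In degree three that part is the irreducible space
\begin{equation}\label{eq:kernel}
 \mathsf K=\operatorname{span}\{u^3\otimes\Omega_u:u\in U_1\},\qquad
 \Omega_u=(u\otimes y_1)\wedge(u\otimes y_2)\wedge(u\otimes y_3),
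\end{equation}
where $y_1,y_2,y_3$ is a basis of $U_0^*$. Local sections of $\cP$ are the holomorphic $\mathsf K$-valued functions $f$ with $df=0$.

\begin{lemma}\label{lem:gap}
For $i\leq2$, pullback is an isomorphism $\HH^i(\cY,\rho^{-1}\cK)\to\HH^{i+3}(\cY,F^6\DR_\cY)$.
\end{lemma}
\begin{proof}
It suffices to show that the cone of $\rho^{-1}F^6\DR_B\to F^6\DR_\cY$ is exact in degrees below six. Locally, $\cY$ is the product of an open subset of $B$ and a polydisc $O$. By the relative Poincar\'e lemma, $\rho^{-1}F^6\DR_B$ is quasi-isomorphic to the subcomplex $F^6\DR_B\mathbin{\widehat\otimes}\Omega_O^\bullet$. The quotient by this subcomplex has a finite filtration with graded pieces
\[
 \Gr_F^{6-k}\DR_B\mathbin{\widehat\otimes}\Omega_O^a[-a],\qquad1\leq k\leq a.
\]
For $k\geq1$, the Higgs complex $\Gr_F^{6-k}\DR_B$ meets $\Gr^3\VV$ only in a degree below three. Its cohomology therefore lies in $\Gr^0\VV$, in degree $6-k$. The total degree is $6-k+a\geq6$.
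\end{proof}

Say that a sheaf satisfies the \emph{identity principle} if a section on a connected open set vanishes as soon as one of its germs does. This holds for $\cP$, and for $\cP/\WW$ whenever $\WW\subset\cP$ is a local system. Local systems always have finite rank.

\begin{lemma}\label{lem:identity}
The sheaf $\cP'$ satisfies the identity principle.
\end{lemma}
\begin{proof}
The first differential $A$ of $\cK$ has constant coefficients on $\mathbb D$. Let $A'$ be a constant coefficient operator whose rows generate the relations among the rows of $A$. By the Ehrenpreis--Malgrange theorem \cite[Section 7.6]{HorSCV}, applied to $A$ together with $\bar\partial$, the equation $Af=f'$ is locally solvable in holomorphic functions exactly when $A'f'=0$. Hence $A'$ embeds $\cP'$ locally in a free $\mathcal O$-module.
\end{proof}

\subsection{Continuation across divisors}
\begin{lemma}\label{lem:divisors}
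Let $\varphi$ be a reduced local equation in $\mathbb D$ for the preimage of a divisor of $B$. Then $\varphi=\det(\partial\varphi/\partial z_{ij})=0$ defines a set of codimension at least two.
\end{lemma}
\begin{proof}
Otherwise the determinant vanishes on a smooth open piece $\widetilde Z$ of the hypersurface. The map $[d\varphi]:\widetilde Z\to\PP^8$ then has positive dimensional fibers, along which the affine tangent hyperplane is constant. General fibers of a Gauss map are open in linear spaces \cite[Section 2]{GH}. Thus a general point of $\widetilde Z$ lies on a piece of a complex line inside $\widetilde Z$.

The Ax--Lindemann theorem \cite{UY} says that the maximal irreducible algebraic subsets of the preimage of a subvariety of $B$ are weakly special. Since $\mathbb D$ is irreducible, a proper weakly special subvariety of positive dimension lies in a proper special subvariety. There are countably many of the latter. By Baire's theorem, an open piece of $\widetilde Z$ is therefore a totally geodesic complex hypersurface.

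Move one of its points to the origin. Its tangent space is a hyperplane $\xi^\perp\subset M_3(\C)$, stable under the curvature product $ab^*c+cb^*a$. Using the isotropy group, make $\xi$ diagonal with $\xi_{11}\neq0$. The matrix units $a=E_{12}$, $b=E_{32}$ and $c=E_{31}$ lie in $\xi^\perp$, but their product is $E_{11}$, which does not. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:extension}
Let $B^\circ\subset B$ be a nonempty Zariski open subset and $O\subset B$ a small ball. A germ of $\cP$ that continues analytically along every path in $O\cap B^\circ$ extends to a section over $O$. Consequently:
\begin{enumerate}
\item every local system $\WW^\circ\subset\cP|_{B^\circ}$ extends to a local system $\WW\subset\cP$ on $B$;
\item for every local system $\WW\subset\cP$ on $B$, sections of $\cP/\WW$ over $O\cap B^\circ$ extend uniquely to $O$.
\end{enumerate}
\end{lemma}
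\begin{proof}
We first show that $\xi\wedge{}$ is injective on $\mathsf K$ for a covector $\xi=\sum\xi_a\otimes y_a$ with $\det\xi\neq0$. Write an element of $\mathsf K$ as $\sum c_iu_i^3\otimes\Omega_{u_i}$, and let $\varepsilon$ be the functional $\sum c_i\operatorname{ev}_{u_i}$ on sextic polynomials on $U_1$. The components of $\xi\wedge\Omega_u$ are, up to sign, the tensors $(\xi_a\wedge u)\otimes u\otimes u$. If $\xi$ annihilates our element, then $\varepsilon$ vanishes on the ideal generated by the coordinates of the maps $u\mapsto\xi_a\wedge u$. These linear forms have no common nonzero root, so they span $U_1^*$. Hence $\varepsilon=0$, and the element is zero.

We may assume that the complement of $B^\circ$ is a divisor, with reduced local equation $\varphi$. Near a point of it where $\det(d\varphi)\neq0$, choose coordinates $(w_1,w')$ with $w_1=\varphi$. By the injectivity just proved, $df=0$ implies a system
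\[
 \partial_1f=\sum_{i>1}A_i(w)\,\partial_if
\]
with holomorphic coefficients. Any branch of our germ is holomorphic near a slice $\{w_1=\epsilon,\ |w'|\leq\delta\}$, with $\delta$ fixed and $\epsilon\neq0$ arbitrarily small. In the linear Cauchy--Kovalevskaya theorem, the domain of existence depends only on the coefficients and on $\delta$ \cite[Section 9.4]{HorPDE}. For small $\epsilon$ the branch therefore extends across $w_1=0$, and it is single valued there.

By Lemma~\ref{lem:divisors}, the germ now continues along every path in the complement in $O$ of an analytic set of codimension at least two. That complement is simply connected, and Hartogs's theorem finishes the extension. Statement (i) follows at once. For (ii), a local lift to $\cP$ of a section of $\cP/\WW$ continues along every path, since the lifts form a covering space.
\end{proof}

\subsection{Reduction to a local system}
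\begin{lemma}\label{lem:rigidity}
Every local system $\WW$ on $B$ is semisimple, and $H^2(B,\WW)=H\cup H^0(B,\WW)$.
\end{lemma}
\begin{proof}
Both assertions may be checked on a finite Galois cover. By Margulis superrigidity \cite[Chapter VIII]{Margulis}, on such a cover $\WW$ comes from a finite dimensional representation of $\mathrm{SU}(3,3)\times\mathrm{SU}(6)$, so it is semisimple. A nontrivial irreducible unitary representation of $\mathrm{SU}(3,3)$ has no $(\mathfrak g,K_\infty)$-cohomology, with any finite dimensional coefficient, below the real rank three \cite[Chapter V, Section 3]{BW}. By Matsushima's formula, $H^2$ is then the product of $H^0$ with the invariant classes of degree two. These form a line, which must contain $H$.
\end{proof}

\begin{proposition}\label{prop:localsystem}
Let $S^\circ\subset S$ be a nonempty Zariski open subset, and let $\rho:\cT^\circ\to B$ be the projection from the universal curve over $S^\circ$. Let $L$ be any local system on $S^\circ$, and $l$ a nonzero global section. Then
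\[
 (\omega\cup H)\otimes l\neq0\qquad\text{in }\HH^2(\cT^\circ,\rho^{-1}\cK\otimes L).
\]
\end{proposition}
\begin{proof}
The map $\rho$ is smooth, and its nonempty fibers are open subsets of products of projective spaces. Its image $B'$ contains a complete intersection curve $T$, which meets every divisor. Thus $B\setminus B'$ has codimension at least two. In particular, $\pi_1B'=\Gamma$, and Lemma~\ref{lem:rigidity} holds on $B'$. Choose a dense Zariski open $B^\circ\subset B'$ over which $\rho$ is a topological fiber bundle \cite{Verdier}. Put $L_0=H^0(S^\circ,L)$.

\smallskip
\noindent\textit{Step 1: sections along the fibers.}
For $b\in B^\circ$, the sequence
\[
 \pi_1\rho^{-1}(b)\longrightarrow\pi_1\cT^\circ\longrightarrow\Gamma\longrightarrow1
\]
is exact, since $\rho$ is smooth with connected fibers \cite[Lemma 1.5]{Nori83}. The group $\pi_1T$ surjects onto $\Gamma$ and acts trivially on $L$. Hence $H^0(\rho^{-1}(b),L)=L_0$. For a sheaf $\mathcal F$ on $B'$ satisfying the identity principle, it follows that
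\begin{equation}\label{eq:directimage}
 \rho_*(\rho^{-1}\mathcal F\otimes L)=\mathcal F\otimes L_0.
\end{equation}
Indeed, the image of a section in $\rho^{-1}\mathcal F\otimes(L/L_0)$ vanishes over $B^\circ$, hence everywhere. Sections of $\rho^{-1}\mathcal F$ descend because the fibers are connected.

\smallskip
\noindent\textit{Step 2: descent in degree one.}
Let $\WW_0\subset\cP$ be a local system on $B$, and let $\eta\in\HH^1(\cT^\circ,\rho^{-1}(\cK/\WW_0)\otimes L)$. We claim that, for some larger local system $\WW\subset\cP$, the image of $\eta$ comes from $\HH^1(B',\cK/\WW)\otimes L_0$.

For any $\WW$, put $\mathcal Q=\cP/\WW$ and consider
\[
 (\cK/\WW)\otimes L_0\longrightarrow R\rho_*\bigl(\rho^{-1}(\cK/\WW)\otimes L\bigr).
\]
This is injective on cohomology sheaves, because $\rho$ has local sections. Apply \eqref{eq:directimage} to $\mathcal Q$ and, using Lemma~\ref{lem:identity}, to $\cP'$. We find that the cone has no cohomology in degrees at most zero, and that its first cohomology sheaf is $R^1\rho_*(\rho^{-1}\mathcal Q\otimes L)$. The obstruction to descent is thus a global section $o_\WW$ of this sheaf, compatible with enlarging $\WW$.

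Over $B^\circ$ the sheaf is $\mathcal Q\otimes R^1\rho_*L$. There $o_{\WW_0}$ is a morphism from the local system $(R^1\rho_*L)^\vee$ to $\cP/\WW_0$. By the identity principle, the preimage in $\cP$ of its image is a local system on $B^\circ$. Extend it to $\WW$ by Lemma~\ref{lem:extension}(i). Then $o_\WW$ vanishes over $B^\circ$.

Near an arbitrary point of $B'$, represent $o_\WW$ by a torsor under $\rho^{-1}\mathcal Q\otimes L$ on $\rho^{-1}(O)$, for a ball $O$. After shrinking $O$, we may assume that $\rho$ has a section over $O$ along which the torsor is trivial. Over $O^\circ=O\cap B^\circ$ the torsor comes from $H^1(O^\circ,\mathcal Q\otimes L_0)$, by \eqref{eq:directimage}. Along the section, $L$ is constant and has $L_0$ as a direct summand. So this class is zero, and the torsor has a section over $\rho^{-1}(O^\circ)$.

That section extends over $\rho^{-1}(O)$. To see this, work in a small product neighborhood on which $L$ and the torsor are trivial. There the section is a tuple of sections of $\mathcal Q$ over the intersection of a ball with $B^\circ$, and Lemma~\ref{lem:extension}(ii) extends it uniquely. Hence $o_\WW=0$, proving the claim.

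\smallskip
\noindent\textit{Step 3: the degree.}
Suppose that the class in the proposition vanishes. Then $H\otimes\omega\otimes l\in H^2(\cT^\circ,\C\omega\otimes L)$ is the boundary of a class $\eta$ as in Step~2, with $\WW_0=\C\omega$. After enlarging to $\WW$, it is therefore the pullback of a class
\[
 x\in\ker\bigl(H^2(B',\WW)\otimes L_0\longrightarrow\HH^2(B',\cK)\otimes L_0\bigr).
\]
By Lemma~\ref{lem:rigidity}, $x=H\cup\beta$ with $\beta\in H^0(B,\WW)\otimes L_0$.

Restrict to the fiber $T$ of $\cT^\circ\to S^\circ$. The group $H^2(T,\WW)$ is the space of $\Gamma$-coinvariants of $\WW$. By semisimplicity, the invariants inject into it. Since $H$ has nonzero degree on $T$, we get $\beta=\omega\otimes l$. Thus $\omega\cup H$ vanishes in $\HH^2(B',\cK)$, and hence in $H^5(B',\VV)$.

On the other hand, $\omega\cup H\neq0$ in $H^5(B,\VV)$, by the hard Lefschetz theorem for a polarized variation on the ninefold $B$ \cite{Zucker}. As a class on $P|_B$ it has Hodge type $(7,1)$. A class that vanishes outside a subset of codimension two has only Hodge components of types $(a,b)$ with $a,b\geq2$ \cite{Deligne}. This is the required contradiction.
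\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Let $\cY$ be quasi-projective and smooth over $B$, and put $P_\cY=P\times_M\cY$. The space $F^6H^8(P_\cY)$ is the hypercohomology of the logarithmic complex $\Omega^{\geq6}$ on a compactification \cite{Deligne}. It therefore maps functorially to the analytic group $\HH^8(P_\cY,\Omega^{\geq6})$. Locally on $\cY$, the abelian scheme is a product with a real torus whose translations are holomorphic. Averaging forms over these translations preserves $d$ and Hodge type. Keeping the component with coefficients in $\VV$ and using Lemma~\ref{lem:gap}, we obtain a functorial map
\begin{equation}\label{eq:comparison}
 F^6H^8(P_\cY)\longrightarrow\HH^5(\cY,F^6\DR_\cY)=\HH^2(\cY,\rho^{-1}\cK).
\end{equation}
It sends $\omega\cup H$ to the product of the section $\omega$ of $\cP$ with the class $H$.

Suppose that $\omega\cup H$ is negligible, with data as in Definition~\ref{def:negligible}. After shrinking, $\cU$ is finite \'etale over an open $S^\circ\subset S$, and the pair $(\mathcal C,c_0\cup c_1)$ is a topological fiber bundle over $\cU$. By \eqref{eq:comparison}, there is a class $\gamma\in\HH^2(\cT\times_S\mathcal C,\rho^{-1}\cK)$ with $c_1^*\gamma-c_0^*\gamma=\omega\cup H$.

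The fibers $C$ of $\mathcal C$ are connected affine curves, so the pairs $(C,\{c_0,c_1\})$ have cohomology only in degree one. Let $L'$ be the resulting local system on $\cU$. Let $l'$ be its nonzero section given by the coboundary of the function $(0,1)$ on $\{c_0,c_1\}$. The exact sequence of the pair gives
\[
 (c_1^*\gamma-c_0^*\gamma)\otimes l'=0\qquad\text{in }\HH^2(\cT\times_S\cU,\rho^{-1}\cK\otimes L').
\]
Taking for $L$ the direct image of $L'$ on $S^\circ$ contradicts Proposition~\ref{prop:localsystem}.
\end{proof}

\section{Divisible Lawson homology and homotopy of the closure}\label{sec:conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $P,\omega,\cV,\zeta,\Phi$ from Sections~\ref{sec:theta} and~\ref{sec:hecke}. By \eqref{eq:zeta} and Theorem~\ref{thm:obstruction}, the class $\zeta^*\omega$ is not negligible. Theorem~\ref{thm:annihilate} supplies $X$ and $g$ with $g\Phi_*=0$ and $g(\zeta_s)$ of infinite order.

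By Proposition~\ref{prop:divisible}, $C\,g(e\cD)$ is a divisible subgroup of $\NS_p(X)$, for a single $p\geq1$. It contains the element $C\,g(\zeta_s)$ of infinite order, so it contains $\Q$. Its image in the finitely generated group $H_{2p}(X,\Z)$ is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chow}]
The preimage of $\Q$ in $\CH_p(X)$ is an extension of divisible groups, hence divisible. Let $U$ be the complement of the support of a cycle representing $1\in\Q$. The kernel of $\NS_p(X)\to\NS_p(U)$ is generated by the components of that support. It therefore meets $\Q$ in a nonzero cyclic group.
\end{proof}

The passage to higher degrees is a Lawson homology analogue of Schoen's degeneration argument for exterior products \cite{Schoen00}.

\begin{lemma}\label{lem:product}
Let $z\in\NS_p(X)$ have infinite order, and let $m\geq1$. For a very general elliptic curve $E$, there are $\gamma_1,\ldots,\gamma_m\in H_1(E,\Z)$ such that $z\times\gamma_1\times\cdots\times\gamma_m$ has infinite order in $L_pH_{2p+m}(X\times E^m)$.
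\end{lemma}
\begin{proof}
Choose an elliptic surface with a zero section over a smooth projective curve $C$, with fibers $E_t$ and an irreducible nodal fiber $E_0$. Represent $z$ by a cycle and define
\[
 f_t:E_t^m\longrightarrow Z_p(X\times E_t^m),\qquad
 f_t(x)=z\times([x_1]-[0])\times\cdots\times([x_m]-[0]).
\]
This factors through the smash power of $E_t$. Its restrictions to smash products of loops represent the products in the statement. The Hurewicz map of a topological abelian group is split injective. Hence these products are all torsion exactly when $f_t$ is zero on $H_m(-,\Q)$.

Suppose that this happens for uncountably many $t$. Let $K_{k,t}$ be the compact space of differences of effective cycles of total degree at most $k$ on $X\times E_t^m$, for a fixed embedding of the whole family. For one $k$ and infinitely many $t$, the map $f_t$ is already zero in $H_m(K_{k,t},\Q)$.

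The spaces $K_{k,t}$ form a proper family over $C$. It is the quotient of a finite union of fiber products of relative Chow varieties by a Zariski closed equivalence relation. By proper descent, its cohomology sheaves on $C$ are algebraically constructible. The maps $f_t^*$ on $H^m(-,\Q)$ thus form a morphism of constructible sheaves, which vanishes generically. Its target has no sections supported at $0$, since $H^*(E_0^m,\Q)$ injects into the cohomology of a nearby fiber. So $f_0^*=0$ as well.

Let $\gamma$ generate $H_1(E_0,\Z)$. It lifts to a path from $0$ to $\infty$ in the normalization $\PP^1$. For any projective $Y$, localization in Lawson homology \cite{LF} gives maps
\[
 L_pH_{i+1}(Y\times E_0)\longrightarrow L_pH_{i+1}(Y\times\C^*)\longrightarrow L_pH_i(Y\times\{0,\infty\}),
\]
whose composite sends $u\times\gamma$ to $\pm(u,-u)$. Applying this $m$ times shows that $z\times\gamma^{\times m}$ has infinite order. This contradicts $f_0^*=0$. Since the $j$-invariant of the family is nonconstant, the lemma follows.
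\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lawson}]
The case $m=0$ is Theorem~\ref{thm:main}. For $m\geq1$, apply Lemma~\ref{lem:product} to $1\in\Q\subset\Griff_p(X)$. Multiplication by $\gamma_1\times\cdots\times\gamma_m$ then embeds $\Q$ in $L_pH_{2p+m}(X_m)$. For $m\leq a$, the variety $X_m$ is a retract of $X_a$, which proves (i).

By \cite[Theorem 1.1]{Hu}, inclusion identifies $\pi_m\CR_p$ with $L_pH_{2p+m}$ for $m\geq2$. It identifies $\pi_1\CR_p$ with the kernel of a homomorphism from $L_pH_{2p+1}$ to a free abelian group, and this kernel contains every divisible subgroup. Thus $\pi_m\CR_p(X_a)$ contains $\Q$, necessarily as a direct summand. The closure is weakly equivalent to the product of the Eilenberg--Mac Lane spaces of its homotopy groups \cite[Corollary 1.2]{Hu}. This proves (ii).
\end{proof}

\begin{remark}
Taking products with projective spaces gives the same results for all larger $p$. The construction uses very general parameters, so it provides no example over $\overline\Q$. It does not treat codimension two. We also do not know whether the Griffiths group of a smooth projective variety can contain $\Q/\Z$: Theorem~\ref{thm:annihilate} detects only classes of infinite order, and so does not carry the second part of Corollary~\ref{cor:chow} to the projective case.
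\end{remark}

\end{document}
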